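# Agnostic Tomography of Mixtures of Product States by Single-Site Measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to approximate an arbitrary quantum state on $d$ sites by a mixture of $k$ product states. Let $\mathrm{opt}$ be the smallest trace distance attained by such a mixture. For every fixed $k$ and every fixed local dimension, we give a polynomial-time procedure that returns a mixture of $k$ product states with error $O\{t\log^3(e+1/t)\}$, where $t=\mathrm{opt}+\varepsilon$. It uses $\widetilde O(d/\varepsilon^2)$ copies and measures every site separately. No condition is imposed on the weights, the separation or the purity of the components. To our knowledge, an efficient dimension-free guarantee for this model was previously available only for a single product state of qubits. The main tool is a comparison inequality. It shows that one product measurement, built from rough estimates of the components, preserves the trace distance between all nearby mixtures up to a constant free of $d$. Such a measurement can be found in $O(\log\log d)$ rounds, and in one round for qubits.

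## 1. INTRODUCTION

Many-body quantum states are routinely described by simple models, since a general state has exponentially many parameters. Such models are rarely exact. Agnostic tomography therefore asks for a model whose fit is comparable to the best one in a given class, with no assumption on the state. Polynomially many copies often suffice (Bădescu and O'Donnell, 2021), but the generic procedures take exponential time. Faster procedures have been developed for pure product states (Bakshi et al., 2025), stabilizer states (Chen et al., 2025) and bosonic Gaussian states (Arulandu et al., 2026). Agnostic learners have also been used to learn superpositions of structured pure states (Arunachalam and Dutt, 2026).

Much less is known for classes of mixed states. The closest work is Arulandu et al. (2025), who identify efficient agnostic tomography of such classes as a central open problem. They solve it for a single product state of qubits, with error $O\{\mathrm{opt}\log(1/\mathrm{opt})\}+\varepsilon$. However, a product state has no correlation between sites. A basic correlated model lets a common latent variable with $k$ values select the product state. Examples are an unobserved fluctuation of the preparation device and the choice among several mean-field phases. This model is difficult even in the classical case. Noiseless mixtures of product distributions can be learned for fixed $k$ (Feldman et al., 2008; Chen and Moitra, 2019). Under misspecification, Diakonikolas et al. (2016) handle two balanced binary components with error $O(\mathrm{opt}^{1/6})$. They ask whether the error can be made nearly linear and whether balancedness can be removed.

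We show that mixtures of any fixed number of product quantum states can be learned with nearly linear error. The quantum problem has an obstacle of its own: measuring sites separately can erase almost all of the trace distance, even between separable states (Eggeling and Werner, 2002). For one product state, it is enough to compare parameters before and after the measurement. For mixtures this fails, because very different parameters can give nearly the same state. We therefore prove a comparison inequality for arbitrary signed combinations of product states.

The procedure has three steps. First, we build a product measurement from the current estimates of the components. Second, we fit a mixture robustly to the outcomes. Third, we use the fitted components to build the next measurement.

Several ingredients have precedents.

- Reducing tomography to robust classical estimation in a learned basis is due to Arulandu et al. (2025). Adaptive refinement of bases also appears in Chen et al. (2023).
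- Norms closely related to ours characterize the distance between two product distributions (Arulandu et al., 2025) and between two product states (He et al., 2026).
- The robust fit uses the filtering method of Diakonikolas et al. (2016). It treats weighted sums over sites as proxies for the latent variable, as Fan and Liao (2022) do in factor models.
- Fourth-root pilot estimates (Doss et al., 2023) and expansions around rough components (Liu and Moitra, 2022) are known for Gaussian mixtures.

Section 2 describes the model, the procedure and the three theorems. Section 3 discusses what remains open. The theorems are proved in Appendix A, and the supporting lemmas in Appendix B.

## 2. METHODOLOGY

### 2.1. The Model Setup

Consider $d\ge2$ sites, each of dimension $b$. A *tuple* $m=(m(1),\dots,m(d))$ has one Hermitian matrix for each site. It is a *state tuple* if every $m(j)$ is a density matrix. Write $P_m=\bigotimes_jm(j)$, and define
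$$\mathcal M_k=\Big\{\sum_{l=1}^kw_lP_{\mu_l}:\ w_l\ge0,\ \sum_lw_l=1,\ \mu_l\text{ are state tuples}\Big\}.$$
We receive copies of an arbitrary state $\rho$. Let $\|\cdot\|_1$ be the trace norm and $\mathrm{opt}=\min_{\sigma\in\mathcal M_k}\|\rho-\sigma\|_1/2$. The value of $\mathrm{opt}$ is unknown. Put $\varphi(t)=t\log^3(e+1/t)$, and fix $\varepsilon,\beta\in(0,1/4]$. We use two conditions.

**(C1)** (Fixed complexity) The integers $k\ge1$ and $b\ge2$ are fixed.

**(C2)** (Sample size) Each round uses $n=\lceil Cd\varepsilon^{-2}\log^2\{d/(\varepsilon\beta)\}\rceil$ fresh copies, where $C=C(k,b)$ is sufficiently large.

Neither condition restricts $\rho$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $k$ and $b$ unless stated otherwise. Running time counts operations on real numbers, including diagonalization of $b\times b$ matrices.

For tuples, write $\langle a,e\rangle=\sum_j\mathrm{tr}\{a(j)e(j)\}$ and $\|a\|_\infty=\max_j\|a(j)\|_{\rm op}$, and take squares site by site. For state tuples, define
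$$\chi(m,m')=\sup_a\big\{2\langle a,m-m'\rangle-\langle a^2,m+m'\rangle\big\}.\tag{2.1}$$
Optimize first over the eigenvalues of $a(j)$. This shows that site $j$ contributes the maximum, over orthonormal bases, of $\sum_s(p_s-p_s')^2/(p_s+p_s')$. Here $p$ and $p'$ are the outcome distributions of $m(j)$ and $m'(j)$ in that basis. Thus each site contributes at most $2$. The square root of this classical discrepancy is a metric (Le Cam, 1986), so $\sqrt\chi$ is a metric too.

### 2.2. Adapted Measurements and a Comparison Inequality

The measurement has to depend on the state. For example, take a pure qubit state whose Bloch vector is not on a coordinate axis. Compare its $d$-th tensor power with the same state depolarized at rate $d^{-3/4}$ per site. Their trace distance tends to one. Under random Pauli measurements, the distance between the outcome distributions tends to zero.

We adapt the measurement to state tuples $\xi_1,\dots,\xi_k$, called *centers*. At each site $j$, independently, choose $i\le k$ uniformly. Then choose uniformly one of the following $b^2-b+1$ bases:

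- a fixed eigenbasis $\{|s\rangle\}$ of $\xi_i(j)$;
- for each $s<t$, that basis with $|s\rangle,|t\rangle$ replaced by $(|s\rangle\pm|t\rangle)/\sqrt2$;
- for each $s<t$, that basis with $|s\rangle,|t\rangle$ replaced by $(|s\rangle\pm\mathrm i|t\rangle)/\sqrt2$.

Measure in the chosen basis, and record the choices and the result. There are $h=kb(b^2-b+1)$ possible records per site. Denote this measurement by $\Lambda$. We identify distributions with diagonal matrices and let $\Lambda$ act on tuples site by site. Then $\Lambda P_m=P_{\Lambda m}$.

**Theorem 1.** *Assume (C1). Let $m_1,\dots,m_r$ be state tuples with $\min_i\chi(m_l,\xi_i)\le F$ for every $l$. Then, for every $c\in\mathbb R^r$,*
$$\Big\|\sum_lc_lP_{m_l}\Big\|_1\le C(k,b,r,F)\,\Big\|\sum_lc_lP_{\Lambda m_l}\Big\|_1.$$

The proof is in Appendix A.1. The inequality has no additive error and no dependence on $d$. It thus remains informative however nearly the terms cancel. Moreover, the centers need only constant accuracy.

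### 2.3. Robust Fitting of the Outcomes

We next fit the model to the outcomes of a given measurement. We first downweight outliers and obtain pilot estimates, whose squared errors are of the order of the misspecification. A convex program then corrects their first-order effect on the mixture. Distant components are separated beforehand by thresholding a weighted sum over sites.

**Theorem 2.** *Assume (C1)–(C2), and let the centers be arbitrary. From $n$ outcomes of $\Lambda$ on $\rho$, one can compute $\widehat\sigma\in\mathcal M_k$ such that, with probability at least $1-\beta$,*
$$\|\Lambda\widehat\sigma-\Lambda\rho\|_1\lesssim\varphi(\mathrm{opt}+\varepsilon).$$
*The running time is $\mathrm{poly}(n)\,(d/\varepsilon)^{\mathrm{poly}(k,b)}$.*

The proof is in Appendix A.2. Theorem 2 controls only the outcome distribution. To pass to the state by Theorem 1, we still need good centers.

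### 2.4. Iterated Adaptation and the Final Estimator

Start with maximally mixed centers. In each round, measure $n$ fresh copies, apply Theorem 2, and take the $k$ fitted components as the new centers. Stop after $T$ rounds, where $T=2$ if $b=2$ and $T=1+\lceil\log_2\log_2(2d)\rceil$ otherwise. Return the last fit $\widehat\sigma$.

**Theorem 3.** *Assume (C1)–(C2). For every state $\rho$, with probability at least $1-T\beta$, the output $\widehat\sigma\in\mathcal M_k$ satisfies*
$$\|\widehat\sigma-\rho\|_1\le C(k,b)\,(\mathrm{opt}+\varepsilon)\log^3\Big(e+\frac1{\mathrm{opt}+\varepsilon}\Big).$$
*The procedure uses $Tn$ copies, only single-site measurements, and time $\mathrm{poly}(n)\,(d/\varepsilon)^{\mathrm{poly}(k,b)}$.*

The proof is in Appendix A.3. Known lower bounds limit how far Theorem 3 can be improved. Already for $k=1$, no efficient quantum statistical query algorithm has error $o\{\mathrm{opt}\log(1/\mathrm{opt})/\log\log(1/\mathrm{opt})\}$ (Arulandu et al., 2025). The number of copies is optimal up to logarithms, since one binary product distribution needs order $d/\varepsilon^2$ samples. Finally, statistical query algorithms need $d^{\Omega(\sqrt k)}$ resources even for noiseless classical mixtures (Chen and Moitra, 2019).

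If $\rho$ is diagonal, dephasing $\widehat\sigma$ gives a classical mixture with the same error bound. Hence Theorem 3 also covers the setting of the question of Diakonikolas et al. (2016).

## 3. CONCLUDING REMARKS

We have shown that mixtures of a fixed number of product states admit polynomial-time agnostic tomography with dimension-free, nearly linear error. Three questions remain. First, the error has three logarithmic factors, whereas the lower bound has about one. Second, we have not optimized the dependence on $k$ and $b$, and the enumerations make the present procedure impractical. Third, we do not know whether a bounded number of rounds suffices when $b\ge3$.

## APPENDIX A. PROOFS OF THE THEOREMS

For an integer $L\ge1$ and a state tuple $q$, define the set of *tests* and its norm by
$$\mathcal T_q=\{a:\|a\|_\infty\le1,\ \langle a^2,q\rangle\le L\},\qquad\|e\|_q=\max_{a\in\mathcal T_q}\langle a,e\rangle.$$
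Note that $a\in\mathcal T_q$ implies $a^2\in\mathcal T_q$. A tuple is *traceless* if each of its matrices is. The tuple $a_I$ equals $a$ on the set of sites $I$ and vanishes elsewhere.

Diagonal tuples on the outcome space are called *classical* and are viewed as vectors in $\mathbb R^{hd}$. An outcome string $x$ is identified with its indicator vector. For classical arguments, diagonal $a$ suffice in (2.1) and in $\|e\|_q$, and we use only those. In that case $\mathcal T_q$ contains the coordinate vectors, and $\|e\|_q$ is monotone in the absolute values of the entries of $e$. We write $\nu[f]$ for an integral and $|\nu|$ for the mass of a nonnegative measure.

The lemmas cited below are proved in Appendix B, independently of the theorems.

### A.1. Proof of Theorem 1

Take $L=1$ and put $p_l=\Lambda m_l$. Constants may also depend on $r$ and $F$. Let $|c|_I$ and $|c|_I^{\Lambda}$ be the trace norms of the marginals on $I$ of $\sum_lc_lP_{m_l}$ and $\nu=\sum_lc_lP_{p_l}$. We use induction on $r$, for all sets of sites at once. The case $r=1$ is trivial.

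**Case 1: some pair has $\chi(p_l,p_{l'})>3r^2$.** Say the pair is $(1,2)$. Each site contributes at most $2$, so there are $r^2$ disjoint intervals that each contribute at least $1$. By Lemma 3(b), one of them, $I$, satisfies $|c|_{[d]}\lesssim|c|_{I^c}$. By Lemma 1(d), some function $g$ of $x_I$ has $|g|\le5$, $P_{p_1}[g]=1$ and $P_{p_2}[g]=0$.

Put $c_l'=c_lP_{p_l}[g]$ and $c''=c-c'$. Both vectors have at most $r-1$ nonzero entries. By induction,
$$|c|_{[d]}\lesssim|c'|_{I^c}+|c''|_{I^c}\lesssim|c'|^\Lambda_{I^c}+|c''|^\Lambda_{I^c}\le\|g\nu\|_1+\|(1-g)\nu\|_1\le11\|\nu\|_1.$$

**Case 2: all pairs have $\chi(p_l,p_{l'})\le3r^2$.** Put $q=p_1$, and let $\mathcal H$ be the convex hull of the $m_l$. Lemma 2(b) gives $\chi(m_l,m_1)\lesssim1$. Lemmas 1(a), 1(b) and 2(a) then give, for $m\in\mathcal H$ and every tuple $e$,
$$\|e\|_m\lesssim\|e\|_{m_1}\lesssim\|\Lambda e\|_q,\qquad\|\Lambda m-q\|_q\lesssim1.\tag{A.1}$$
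Define
$$\mathfrak M=\max\Big|\sum_lc_l\prod_{t=1}^i\langle\alpha_t,p_l-p_t\rangle\Big|,$$
where the maximum is over $0\le i<r$ and tests $\alpha_1,\dots,\alpha_i\in\mathcal T_q$ supported on disjoint sets of sites.

*Claim.* Let $\Phi$ map tuples into a complex normed space and be affine in each site separately. Suppose that $\|\Phi(m+ze)\|\lesssim1$ whenever $m\in\mathcal H$, $z$ is complex with $|z|\le1$, and $e$ is traceless with $\|\Lambda e\|_q\le1$. Then $\|\sum_lc_l\Phi(m_l)\|\lesssim\mathfrak M$.

To prove this, use Kergin's interpolation formula (Micchelli, 1980):
$$\Phi(m_l)=\sum_{i=0}^{r-1}\int_{\Sigma_i}\Phi^{(i)}\Big(\sum_{t=1}^{i+1}s_tm_t\Big)[m_l-m_1,\dots,m_l-m_i]\,ds.$$
Here $\Sigma_i$ is the simplex of weights, with volume $1/i!$. The formula follows by repeated use of the fundamental theorem of calculus. Its remainder vanishes because it contains the argument $m_l-m_l$.

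Assign the sites independently and uniformly to sets $I_1,\dots,I_i$. Only derivatives at distinct sites are nonzero, so
$$\Phi^{(i)}(m)[e_1,\dots,e_i]=i^i\,E\,\Phi^{(i)}(m)[(e_1)_{I_1},\dots,(e_i)_{I_i}].$$
Fix the sets. For each $t$, take an Auerbach basis of the span of $\{(m_l-m_t)_{I_t}\}_l$ in the norm $\|\Lambda\cdot\|_q$. Its vectors and its coefficient functionals have norm one. By the Hahn–Banach theorem, each functional has the form $\langle\alpha,\Lambda\cdot\rangle$ with $\alpha\in\mathcal T_q$ supported on $I_t$.

Expand in these bases and sum over $l$ with weights $c_l$. There are at most $r^i$ terms, and each coefficient is at most $\mathfrak M$ in absolute value. By Cauchy's estimate and polarization, $\Phi^{(i)}(m)$ is $O(1)$ on the basis vectors. This proves the claim.

By (A.1) and Lemma 1(c), the claim applies to $\Phi(m)=P_m$. Thus $|c|_{[d]}\lesssim\mathfrak M$.

It remains to bound $\mathfrak M$. Take maximizing tests and put $f(x)=\prod_t\langle\alpha_t,x-p_t\rangle$. Their supports are disjoint, so $|\nu[f]|=\mathfrak M$. We check that the claim applies to $\Phi(m)=f^2P_{\Lambda m}$.

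Write $p=\Lambda m$ and $v=z\Lambda e$, and let $t_j=\|p(j)+v(j)\|_1\ge1$. By (A.1) and Lemmas 1(b) and 1(c), $\prod_jt_j\lesssim1$. Hence $\sum_j(t_j-1)\lesssim1$. The absolute value of $P_{p+v}$ is $(\prod_jt_j)P_{p'}$, where $p'(j)=|p(j)+v(j)|/t_j$. Entrywise,
$$|p'(j)-p(j)|\le|v(j)|+(t_j-1)p(j),$$
so $\|p'-q\|_q\lesssim1$. Under $P_{p'}$, each factor of $f$ therefore has mean $O(1)$ and variance at most $\langle\alpha_t^2,p'\rangle\lesssim1$. Each factor is a sum of independent bounded variables. Bernstein's and Hölder's inequalities give $P_{p'}[f^2]\lesssim1$, as required.

The claim now yields $\|f^2\nu\|_1\lesssim\mathfrak M$. By the Cauchy–Schwarz inequality,
$$\mathfrak M^2\le\|\nu\|_1\|f^2\nu\|_1\lesssim\|\nu\|_1\mathfrak M.$$
Thus $|c|_{[d]}\lesssim\mathfrak M\lesssim\|\nu\|_1$. ∎

### A.2. Proof of Theorem 2

Let $\sigma=\sum_lw_lP_{\mu_l}$ attain $\mathrm{opt}$, and put $p_l=\Lambda\mu_l$ and $P_l=P_{p_l}$. We build a list of candidates for every level $\gamma=2^i\varepsilon\le1/4$ with $i\ge0$, and select from their union. We analyze a level with $\mathrm{opt}+\varepsilon\le\gamma\le2(\mathrm{opt}+\varepsilon)$. If none exists, then $\mathrm{opt}+\varepsilon>1/8$ and any output suffices.

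Set $L=\lceil K_0\log(1/\gamma)\rceil$, where $K_0\ge2$ is fixed in Step 5. Constants in the error bounds of Steps 1–4 do not depend on $K_0$. To *guess* a quantity means to enumerate its possible values.

**Step 0: sampling events and filtering.** Couple the outcomes with independent labeled draws $(X_i,Z_i)$ from $\sum_lw_lP_l$, with mismatch probability at most $\mathrm{opt}$. Let $\nu_0$ be the empirical law of the outcomes, and let $G_l=n^{-1}\sum_{i:Z_i=l}\delta_{X_i}$.

A *comparison set* is a set $\{x:\sum_{i\le2k}c_iP_{m_i}(x)>0\}$, with classical state tuples $m_i$, or its complement. Halfspaces are comparison sets, since the log-ratio of two product laws can be any linear function, up to a constant.

With probability at least $1-\beta/2$, we have $\|\nu_0-\sum_lG_l\|_1\le2\gamma$ and, for every $l$,
$$|G_l(E)-w_lP_l(E)|\le\gamma,\tag{A.2}$$
$$|G_l[f^2]-w_lP_l[f^2]|\le\gamma\{P_l[f]^2+\langle a^2,p_l\rangle+1\}.\tag{A.3}$$
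Here $E$ is any intersection of two comparison sets, and $f=a_0+\langle a,x\rangle$ is any affine function with $\|a\|_\infty\le1$.

The first assertion is Hoeffding's inequality. A comparison set is defined by a polynomial of degree $d+1$ in $O(d)$ parameters. The class thus has VC dimension $O(d\log d)$ (Goldberg and Jerrum, 1995), which gives (A.2).

For (A.3), let $Y=(1,(x-p_l)/\sqrt{p_l+1/(hd)})$, with entrywise operations. Then $f=\theta^\top Y$, where $\|\theta\|^2$ is at most the expression in braces. Also $P_l[YY^\top]\preceq I$. Under $P_l$, the variable $\|Y\|^2-1$ is a sum of independent terms in $[0,2hd]$ with total mean at most $hd$. Truncation at $\|Y\|^2\le U=O\{d\log(nd/\beta)\}$ therefore affects no draw with label $l$, except with probability $\beta/(10k)$, and it changes the second moment by at most $1/n$. The matrix Bernstein inequality (Tropp, 2012) bounds the operator-norm deviation of the truncated average by $O(\sqrt{U\ell/n}+U\ell/n)$, where $\ell=\log(d/\beta)$. Condition (C2) now gives (A.3). We work on these events from now on.

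Steps 1–4 take a nonnegative measure $\nu$ with at most $n$ atoms, an integer $r$, and a number $\eta\ge k\gamma$. We analyze them under the following hypothesis. For some $A\subset[k]$ of size $r$, with $G=\sum_{l\in A}G_l$,
$$\|\nu-G\|_1\le\eta,\qquad W:=\sum_{l\in A}w_l\ge100\eta,\qquad\max_{l,l'\in A}\chi(p_l,p_{l'})\le2L.\tag{A.4}$$
In these steps $l$ ranges over $A$. Put $P=\sum_lw_lP_l$ and $\delta=\eta L^2$.

We maintain a measure $\omega$, initially $\nu$. To *filter* by a function $s\ge0$ is to multiply $\omega$ by $1-s/\max s$, with the maximum taken over its support. This removes an atom, so it happens at most $n$ times. A run is abandoned if $\omega$ becomes zero.

For the analysis, write $\omega=\omega_g+\omega_b$. Initially $\omega_g=\min(\nu,G)$, and both parts are multiplied by the same factors. We have
$$|G-\omega_g|+|\omega_b|\le\eta.\tag{A.5}$$
Filtering preserves (A.5) whenever $\omega[s]\ge2G[s]$, because then $\omega_b[s]\ge\omega_g[s]$. By (A.2) and (A.5), $|\omega(E)-P(E)|\le2\eta$ for the sets in (A.2).

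**Step 1: a reference point.** Let $q=\omega[x]/|\omega|$ and $a\in\mathcal T_q$. The variable $V=\langle a^2,x\rangle$ satisfies $\omega(V\le2L)\ge|\omega|/2$. Hence $P_l(V\le2L)>1/4$ for some $l$. Since $\mathrm{var}_{P_l}(V)\le P_l[V]$, Chebyshev's inequality gives $\langle a^2,p_l\rangle\le8L$.

Lemma 1(a) and (A.4) then give $\langle a^2,p_i\rangle\lesssim L$ and $|\langle a,p_i-p_{i'}\rangle|\lesssim L$ for all $i,i'\in A$. By (A.3), $G[\langle a,x-p_l\rangle^2]\lesssim L^2W$ for every $l$.

Put $f=\langle a,x-q\rangle$ and $\varsigma^2=\omega[f^2]/|\omega|$. Since $\omega[f]=0$, we have $|\omega_g[f]|=|\omega_b[f]|\le\varsigma\sqrt{\eta|\omega|}$. Also $|\omega_g|\ge0.98W$ and $|\omega|\le1.02W$. It follows that
$$|\langle a,p_l-q\rangle|\le\varsigma/9+O(L),\qquad G[f^2]\le\{\varsigma^2/20+O(L^2)\}W.$$
Thus $\omega[f^2]\ge2G[f^2]$ if $\varsigma\ge C_1L$, for a large constant $C_1$.

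Apply Lemma 5(a) to the covariance matrix of $\omega$. By the Cauchy–Schwarz inequality, one of the two returned tests maximizes $\varsigma^2$ up to a constant factor. If it has $\varsigma\ge C_1L$, filter by $f^2$, recompute $q$, and repeat. At termination $\varsigma\lesssim L$ for every test. Consequently,
$$\|p_l-q\|_q\le R:=C_2L\quad\text{for all }l,\tag{A.6}$$
where $C_2\ge1$. We now fix $q$. Write $y=x-q$ and $\mathcal T=\mathcal T_q$, and let $\mathcal T(I)$ be the tests supported on $I$.

**Step 2: removing the effect of outliers on second moments.** For $a\in\mathcal T$, put $f_a=\langle a,y\rangle$, $\tau=5R$ and $s_a=(f_a^2-\tau^2)_+$. Under $P_l$, the mean of $f_a$ is at most $R$ in absolute value, and its variance is at most $\langle a^2,p_l\rangle\le2R$. Bernstein's inequality gives $P_l(|f_a|>t)\le2e^{-(t-R)/3}$ for $t\ge\tau$. Hence $P_l[s_a]\lesssim\gamma$.

Apply (A.3) to $f_a^2$, and apply (A.2) to the level sets of $\min(f_a^2,\tau^2)$. This gives $G[s_a]\le C_3\delta$. Call $a$ *dirty* if $\omega[s_a]>2C_3\delta$. Filtering by $s_a$ for a dirty test preserves (A.5).

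Let $B$ have columns $\sqrt{w_l}(p_l-q)$. Then
$$M:=\omega[yy^\top]=BB^\top+D+N+Z.$$
Here $D$ is block diagonal with one block per site, $N=\omega_b[yy^\top]\succeq0$, and $Z=(\omega_g-P)[yy^\top]$. For a test $a$,
$$|a^\top Za|\le|(G-P)[f_a^2]|+\tau^2\eta+G[s_a]\lesssim\delta.$$
By polarization, $|a^\top Zv|\lesssim\delta$ for all $a,v\in\mathcal T$. If $a$ is not dirty, then $a^\top Na\le\tau^2\eta+\omega[s_a]\lesssim\delta$.

Let $J$ be the smallest power of two with $J\ge2(k+1)^2$. Fix a family of $O(d^2)$ maps $[d]\to[J]$ with uniform, pairwise independent values. For every map and each of its fibers $I$, run the pivoting of Lemma 5(b) on $M$ and $I$. If a returned test is dirty, filter by its score and restart Step 2. We claim that, at termination,
$$\lambda:=\max_{a\in\mathcal T}a^\top Na\lesssim\delta.\tag{A.7}$$

Assume $\lambda\ge\delta$. Write $\tilde a=N^{1/2}a$. Let $a^*$ attain $\lambda$, and put $u=\tilde a^*/\sqrt\lambda$. Since $(a^*)^2\in\mathcal T$,
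$$\sum_j\|N^{1/2}a^*_{\{j\}}\|^2\le2\omega_b[\langle(a^*)^2,x\rangle]+2L\eta\le4L\eta+2\sqrt{\eta\lambda}\lesssim\sqrt{\delta\lambda}.$$
By pairwise independence, some map in the family has
$$\sum_I\|N^{1/2}a_I^*-\tilde a^*/J\|^2\lesssim\sqrt{\delta\lambda},$$
where the sum is over its fibers. By Lemma 3(a), one fiber $I$ is dispensable for the matrix $(B,N^{1/2}u)$.

The pivots $a_t,v_t$ for this fiber are not dirty. Hence $a_s^\top Mv_t=a_s^\top BB^\top v_t+O(\delta)$. Lemma 5(b) gives $a=a_I^*-\sum_tc_ta_t$ with $|c_t|\lesssim1$, such that $|a^\top Mv|\lesssim\delta$ for all $v\in\mathcal T(I^c)$. Moreover,
$$\tilde a=(\sqrt\lambda/J)u+\zeta,\qquad\|\zeta\|\lesssim(\delta\lambda)^{1/4}.$$
Dispensability provides $v$ in a constant multiple of $\mathcal T(I^c)$ with $B^\top v=B^\top a$ and $u^\top\tilde v=u^\top\tilde a$. Since $\|\tilde v\|\lesssim\sqrt\lambda$,
$$O(\delta)\ge\|B^\top a\|^2+\tilde a^\top\tilde v\ge\lambda/J^2-O(\delta^{1/4}\lambda^{3/4}).$$
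This proves (A.7).

We record two consequences. First,
$$|a^\top(M-BB^\top)v|\lesssim\delta\quad\text{for all }I,\ a\in\mathcal T(I),\ v\in\mathcal T(I^c).\tag{A.8}$$
Second, if $g$ takes the values $\pm1$ and $\{g=1\}$ is a comparison set, then
$$\|\omega[gy]-P[gy]\|_q\lesssim\delta.\tag{A.9}$$
Indeed, clip $f_a$ to $[-\tau,\tau]$. The clipped part contributes $O(\tau\eta)$ by (A.2) and (A.5). The remainder is at most $s_a$ in absolute value. Finally, $P[s_a]\lesssim\gamma$ and $\omega[s_a]\le G[s_a]+\lambda\lesssim\delta$.

**Step 3: pilot estimates.** By Lemmas 3(a) and 3(c), there is a set $S$ of fewer than $J$ sites such that every maximal interval $I$ of $[d]\setminus S$ is dispensable for $B$. Guess $S$, and run the pivoting on each interval. Let $\mathcal U$ be spanned by the coordinate vectors at the sites in $S$ and by all the vectors $(Mv_t)_I$. Its dimension is $\mathrm{poly}(k,b)$.

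Let $a\in\mathcal T$ be orthogonal to $\mathcal U$. Then $a=\sum_Ia_I$ and $a_I^\top Mv_t=0$ for the pivots of $I$. By (A.8) and Lemma 5(b), $|a_I^\top Mv|\lesssim\delta$ for all $v\in\mathcal T(I^c)$. Choose $v$ with $B^\top v=B^\top a_I$ by dispensability. Then (A.8) gives $\|B^\top a_I\|^2\lesssim\delta$, so $\|B^\top a\|^2\lesssim\delta$. By duality, $p_l-q$ is within $O(\sqrt{\delta/w_l})$ of $\mathcal U$ in $\|\cdot\|_q$.

This norm lies between the $\ell_\infty$ and $\ell_1$ norms. A Euclidean grid of size $(d/\gamma)^{\mathrm{poly}(k,b)}$ thus gives a $\gamma$-net of the ball of radius $2R$ in $\mathcal U$. For each net point $u$, compute a classical state tuple nearest to $q+u$, to accuracy $\gamma$. Add $q$ to the resulting list. The member $m_l$ closest to $p_l$ satisfies
$$w_l\|m_l-p_l\|_q^2\lesssim\delta,\qquad\|m_l-p_l\|_q\le R.\tag{A.10}$$

**Step 4: first-order correction.** Guess the pilots, and put $Q_l=P_{m_l}$. Write $\partial_eQ_l$ for the derivative of $P_{m_l+ze}$ at $z=0$. By (A.6), (A.10) and Lemma 1(b), $\|\cdot\|_{m_l}\lesssim\|\cdot\|_q$. For traceless $e$, Lemma 1(c) and Cauchy's estimate bound the $i$-th Taylor coefficient of $P_{m_l+ze}$ by $O\{(\|e\|_q/2)^i\}$. Thus, if $m_l+e$ is a state tuple,
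$$\|P_{m_l+e}-Q_l\|_1\lesssim\|e\|_q,\qquad\|P_{m_l+e}-Q_l-\partial_eQ_l\|_1\lesssim\|e\|_q^2.\tag{A.11}$$
For $\|e\|_q>1$ we have used $\|P_{m_l+e}-Q_l\|_1\le2$.

By Lemmas 3(b) and 3(c), we can guess a set $S'$ of fewer than $k^2$ sites such that every maximal interval $I$ of its complement is removable for $(Q_l)$. Fix such an $I$, and let $|c|_{I^c}$ be as in Lemma 3(b).

For $c\in\gamma\mathbb Z^r\cap[-1,1]^r$, let $g_c(x_{I^c})$ equal $1$ where the marginal of $\sum_lc_lQ_l$ on $I^c$ is positive, and $-1$ elsewhere. Let $\Psi\subset\mathbb R^r$ consist of the vectors $(Q_l[g_c])_l$ and the coordinate vectors multiplied by $\gamma$. If $\|c\|_\infty=1$, rounding to the grid gives $|c|_{I^c}\le\max_{\psi\in\Psi}c^\top\psi+2r\gamma$. By removability and homogeneity,
$$|c|_{[d]}+\gamma\|c\|_1\lesssim\max_{\psi\in\Psi}|c^\top\psi|\quad\text{for all }c\in\mathbb R^r.\tag{A.12}$$
Let $\psi_1,\dots,\psi_r$ be a barycentric spanner of $\Psi$, as defined before Lemma 3. Guess the functions $g=g_c$ that occur in it.

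Also guess the following quantities to accuracy $\gamma$:

- weights $\widehat w_l\ge0$ for $w_l$;
- numbers $\theta_{g,l}$ for $w_lP_l[g]$;
- upper bounds $\varrho_l$ for $\|p_l-m_l\|_q$;
- vectors $t_l(j)$ for $p_l(j)$, $j\in S'$, in the $\ell_1$ norm.

Find state tuples $\widehat\mu_l$ such that $\widehat p_l=\Lambda\widehat\mu_l$ satisfy
$$\|\widehat p_l-m_l\|_q\le\varrho_l,\qquad\|\widehat p_l(j)-t_l(j)\|_1\le\gamma\quad(j\in S'),$$
$$\Big\|\Big(\sum_l\theta_{g,l}(\widehat p_l-q)-\omega[gy]\Big)_I\Big\|_q\le C_4\delta\quad\text{for every }I\text{ and its chosen }g.$$
This is a convex program. Since $g$ does not depend on $x_I$, we have $P[gy_I]=\sum_lw_lP_l[g](p_l-q)_I$. By (A.9), the true tuples are feasible for a large constant $C_4$. We can therefore find, in polynomial time, tuples that violate no constraint by more than $\gamma$.

Put $e_l=\widehat p_l-p_l$, so that $\|e_l\|_q\le2\varrho_l+\gamma$. Subtracting the constraints gives $\|\sum_l\theta_{g,l}(e_l)_I\|_q\lesssim\delta$. By (A.11), $|\theta_{g,l}-w_lQ_l[g]|\lesssim\gamma+w_l\varrho_l$. By (A.10), $w_l\varrho_l^2\lesssim\delta$ and $\gamma\|e_l\|_q\lesssim\delta$. Hence each vector $v_s=\sum_l\psi_{s,l}w_l(e_l)_I$ satisfies $\|v_s\|_q\lesssim\delta$.

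Let $c^{(1)},\dots,c^{(r)}$ be the basis dual to $(\psi_s)$. Then $w_l(e_l)_I=\sum_sc_l^{(s)}v_s$. The right side of (A.12) is at most $1$ for every $c^{(s)}$. Since $e^{-L}\le\gamma$, Lemma 6 gives
$$\Big\|\sum_lw_l\partial_{(e_l)_I}Q_l\Big\|_1\le\sum_s\Big\|\sum_lc_l^{(s)}\partial_{v_s}Q_l\Big\|_1\lesssim L\delta.$$
There are $O(1)$ intervals, and the sites in $S'$ contribute $O(\gamma)$. Expand both $P_{\widehat p_l}$ and $P_l$ around $Q_l$ by (A.11). We obtain
$$\Big\|\sum_l\widehat w_lP_{\widehat p_l}-P\Big\|_1\lesssim L\delta=\eta L^3.\tag{A.13}$$

**Step 5: arbitrary weights and distances.** We define lists $\mathcal L(\nu,r,\eta)$ recursively. For $r=0$, the list contains only the zero measure. For $r\ge1$, it contains:

1. all outputs of Steps 1–4;
2. the members of $\mathcal L(\nu,r-1,(K+2)\eta)$, where $K\ge100$ is a constant fixed below;
3. all sums of a member of $\mathcal L(\nu|_E,r_1,3\eta)$ and a member of $\mathcal L(\nu|_{E^c},r-r_1,3\eta)$, for $1\le r_1<r$.

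The sets $E$ in item 3 are obtained as follows. Run Steps 1–3 on the marginal of $\nu$ on each initial segment of sites. For each pair $m,m'$ in a pilot list, take a test $a$ attaining $\|m-m'\|_q$. Use every set $E=\{\langle a,x\rangle>t\}$ with an integer $|t|\le d$.

We claim that, if $|A|=r$ and $\|\nu-\sum_{l\in A}G_l\|_1\le\eta$, some member of the list is within $O(\eta L^3)$ of $\sum_{l\in A}w_lP_l$. We use induction on $r$.

If some $w_l\le K\eta$, then $|G_l|\le(K+1)\eta$, and item 2 applies with $A\setminus\{l\}$. So assume that all $w_l>K\eta$. If all pairs have $\chi\le L$, then (A.13) applies.

Otherwise, restrict to the shortest initial segment on which some pair $l,l'$ has $\chi>L$. Hypothesis (A.4) holds on this segment. Half of the extremal tuple in Lemma 1(a) belongs to $\mathcal T_{p_l}$. Thus (A.6) and Lemma 1(b) give $\|p_l-p_{l'}\|_q\ge c_0L$ for a constant $c_0>0$. By (A.10), the pilot errors are $O(L/\sqrt K)$. Choose $K$ to make them at most $c_0L/8$.

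The test $a$ attaining $\|m_l-m_{l'}\|_q$ then has $\langle a,p_l-p_{l'}\rangle\ge c_0L/2$. The numbers $\langle a,p_i\rangle$, $i\in A$, therefore have a gap of length at least $c_0L/(2k)$. This gap splits $A$ into two nonempty parts. Take the integer $t$ nearest to its midpoint.

Under each $P_i$, the variance of $\langle a,x\rangle$ is at most $2R$. For large $K_0$, Bernstein's inequality bounds the probability of the wrong side of $t$ by $e^{-\Omega(L)}\le\gamma$. This fixes $K_0$. By (A.2), each of $\nu|_E$ and $\nu|_{E^c}$ is within $3\eta$ of the sum of the $G_i$ over its part. Item 3 completes the induction.

**Step 6: selection.** For the chosen level, $\mathcal L(\nu_0,k,2k\gamma)$ contains a measure within $O(\gamma L^3)$ of $\Lambda\sigma$. Each candidate arises from a recursion tree with $O(k)$ nodes and $(d/\varepsilon)^{\mathrm{poly}(k,b)}$ choices per node. This gives the stated running time. Normalize the nonzero candidates, which at most doubles their errors. Each is now the image under $\Lambda$ of a known member of $\mathcal M_k$.

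We use minimum-distance selection (Devroye and Lugosi, 2001). For every pair $Q,Q'$ of candidates, form the comparison set $\{Q>Q'\}$. Estimate the probability of every such set under every candidate to accuracy $\varepsilon$ by simulation, with total failure probability at most $\beta/2$. Select the candidate with the smallest maximal discrepancy from $\nu_0$.

By (A.2), the good candidate has discrepancy $O(\gamma L^3)$, and hence so does the selected one. Evaluating both on their own comparison set shows that they are within $O(\gamma L^3)$ of each other. Finally, $\gamma L^3\lesssim\varphi(\mathrm{opt}+\varepsilon)$ and $\|\Lambda\sigma-\Lambda\rho\|_1\le2\,\mathrm{opt}$. ∎

### A.3. Proof of Theorem 3

Let $\sigma=\sum_lw_lP_{\mu_l}$ attain $\mathrm{opt}$. Each round uses fresh copies. By Theorem 2, with probability at least $1-T\beta$, every round satisfies $\|\Lambda\widehat\sigma-\Lambda\sigma\|_1\le\Delta$, where $\Delta=C\varphi(\mathrm{opt}+\varepsilon)$.

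Call $l$ *heavy* if $w_l>C'\Delta$, for a large constant $C'$. By Lemma 4, in every round each heavy $l$ has a fitted component $m$ with
$$\chi(\Lambda\mu_l,\Lambda m)\lesssim1.\tag{A.14}$$
If $\mu_l$ was within $\chi\le F$ of a center, with $F\ge1$, then Lemma 2(b) gives $\chi(\mu_l,m)\le C''\sqrt F$ for a constant $C''\ge1$. Initially we may take $F=2d$. After $t$ rounds we may thus take $F=(C'')^2(2d)^{2^{-t}}$. For $b\ge3$, every heavy component is therefore within $\chi=O(1)$ of a center in the last round.

For $b=2$, one round achieves this. The bound $\|\alpha\|_\infty\lesssim1$ in Lemma 2(a) gives $\|e(j)\|_1\lesssim\|(\Lambda e)(j)\|_1$ for every $e$. By (A.14) and the Cauchy–Schwarz inequality, $\sum_j\|\mu_l(j)-m(j)\|_1^2\lesssim1$. In the chosen eigenbasis of $m(j)$, let $\xi(j)$ be the diagonal part of $\mu_l(j)$, and let $o_j$ be its off-diagonal entry. Since $\mathrm{tr}\{\xi(j)a(j)^2\}\ge|a(j)_{12}|^2$, formula (2.1) gives $\chi(\mu_l,\xi)\le4\sum_j|o_j|^2\lesssim1$. The measurement depends only on the eigenbases, so we may regard $\xi$ as the center in place of $m$.

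If several heavy components are matched with the same $m$, each has its own such $\xi$. This causes no difficulty. The proofs of Lemma 2 and Theorem 1 use a center only through the fact that it is diagonal in one of the $k$ chosen product bases.

Now consider the last round. Let $\sigma'$ be the heavy part of $\sigma$, so that $\|\sigma-\sigma'\|_1\lesssim\Delta$. Apply Lemma 4 to $\Lambda\widehat\sigma$ and $\Lambda\sigma'$. After deleting components of total weight $O(\Delta)$ from $\widehat\sigma$, we obtain an operator $\widehat\sigma'$ whose components all satisfy (A.14) for some heavy $l$.

By Lemma 2(b) and the triangle inequality for $\sqrt\chi$, these components are also within $\chi=O(1)$ of a center. Theorem 1, with $r\le2k$, gives
$$\|\widehat\sigma'-\sigma'\|_1\lesssim\|\Lambda\widehat\sigma'-\Lambda\sigma'\|_1\lesssim\Delta.$$
Therefore $\|\widehat\sigma-\rho\|_1\lesssim\Delta+\mathrm{opt}\lesssim\varphi(\mathrm{opt}+\varepsilon)$. ∎

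## APPENDIX B. SUPPORTING LEMMAS

**Lemma 1.** *Let $m,m',q$ be state tuples, and put $\chi=\chi(m,m')$.*

*(a) If $\|a\|_\infty\le1$ and $s^2=\langle a^2,m+m'\rangle$, then $|\langle a,m-m'\rangle|\le s\sqrt\chi$ and $s\le\sqrt{2\langle a^2,m\rangle}+\sqrt\chi$. Some such $a$ has $\langle a,m-m'\rangle=s^2=\chi$.*

*(b) We have $\mathcal T_m\subset(1+\|m-q\|_q/L)\mathcal T_q$.*

*(c) For traceless $e$ and complex $z$, $\|P_{m+ze}\|_1\le\exp(|z|^2\|e\|_m^2/L+2|z|\|e\|_m)$.*

*(d) For classical $m,m'$, we have $\|P_m-P_{m'}\|_1\le2\sqrt\chi$. If $\chi\ge1$, some function $g$ has $|g|\le5$, $P_m[g]=1$ and $P_{m'}[g]=0$.*

*Proof.* (a) The first bound follows by scaling $a$ in (2.1). Applying it to $a^2$ gives $s^2\le2\langle a^2,m\rangle+s\sqrt\chi$, which implies the second. In an optimal basis, the eigenvalues $(p_s-p_s')/(p_s+p_s')$ give the extremal tuple.

(b) Let $a\in\mathcal T_m$ and $\langle a^2,q\rangle=Ls^2$ with $s>1$. Both $a/s$ and $a^2/s$ lie in $\mathcal T_q$. Hence $Ls^2\le L+s\|m-q\|_q$, so $s\le1+\|m-q\|_q/L$.

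(c) The support function of the intersection defining $\mathcal T_m$ is the infimal convolution of the two support functions. Thus $e=(mH+Hm)/2+e''$ for Hermitian tuples $H,e''$ with
$$\sqrt{L\langle H^2,m\rangle}+\sum_j\|e''(j)\|_1=\|e\|_m.$$
Subtract a scalar from each $H(j)$ so that $\mathrm{tr}\{m(j)H(j)\}=0$, and adjust $e''$ accordingly. This does not increase the first term. Since $e$ is traceless, it at most doubles the second. At each site,
$$m+z(mH+Hm)/2=(1+zH/2)\,m\,(1+zH/2)-z^2HmH/4.$$
By the Cauchy–Schwarz inequality for Schatten norms, the right side has trace norm at most $1+|z|^2\mathrm{tr}(mH^2)/2$. Add $|z|\|e''(j)\|_1$ and multiply over the sites.

(d) The sum over sites of $\sum_s(\sqrt{p_s}-\sqrt{p_s'})^2$ lies in $[\chi/2,\chi]$. Tensorization of the Hellinger affinity gives $2(1-e^{-\chi/4})\le\|P_m-P_{m'}\|_1\le2\sqrt\chi$. If $\chi\ge1$, the set $E=\{P_m>P_{m'}\}$ has $P_m(E)-P_{m'}(E)\ge1/5$. Take $g=\{1_E-P_{m'}(E)\}/\{P_m(E)-P_{m'}(E)\}$. ∎

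**Lemma 2.** *Let $\xi$ be a state tuple that is diagonal in the chosen eigenbases of one center, and let $\chi(m,\xi)\le F$.*

*(a) For every $a$ with $\|a\|_\infty\le1$, there is a classical $\alpha$ such that $\langle\alpha,\Lambda e\rangle=\langle a,e\rangle$ for all $e$, $\|\alpha\|_\infty\lesssim1$, and $\langle\alpha^2,\Lambda m\rangle\lesssim\langle a^2,m\rangle+F$.*

*(b) For every state tuple $m'$, we have $\chi(m,m')\lesssim\chi_0+\sqrt{F\chi_0}$, where $\chi_0=\chi(\Lambda m,\Lambda m')$.*

*Proof.* (a) Fix a site, and let $\lambda_s$ be the diagonal entries of $\xi$ there. The diagonal part of $a$ is a combination of the eigenbasis projectors. The real and imaginary parts of $a_{st}$ multiply differences of two projectors in the corresponding rotated bases. Under $\xi$, each of these projectors has probability $(\lambda_s+\lambda_t)/2$. Multiply the coefficients by $h/b$ to obtain $\alpha$. Since
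$$\mathrm{tr}(\xi a^2)=\sum_s\lambda_sa_{ss}^2+\sum_{s<t}(\lambda_s+\lambda_t)|a_{st}|^2,$$
we get $\|\alpha\|_\infty\le h/b$ and $\langle\alpha^2,\Lambda\xi\rangle=(h/b)\langle a^2,\xi\rangle$.

Kadison's inequality $(\Lambda^*v)^2\preceq\Lambda^*(v^2)$ and (2.1) give $\chi(\Lambda m,\Lambda\xi)\le F$. Now apply Lemma 1(a) to $(m,\xi)$ and to $(\Lambda\xi,\Lambda m)$.

(b) Apply (a) to the extremal tuple for $\chi=\chi(m,m')$. By Lemma 1(a),
$$\chi=\langle\alpha,\Lambda m-\Lambda m'\rangle\lesssim(\sqrt{\chi+F}+\sqrt{\chi_0})\sqrt{\chi_0}.$$
Rearranging gives the result. ∎

Every compact set in $\mathbb R^r$ contains a basis of its span in which all its elements have coordinates in $[-1,1]$. Any basis of maximal volume has this property. It is called a *barycentric spanner* (Awerbuch and Kleinberg, 2008). Part (b) below is a dimension-free relative of the fact that low-order marginals determine a mixture of product distributions (Chen and Moitra, 2019).

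**Lemma 3.** *(a) Let $q$ be classical, and let $\Phi$ have at most $k+1$ columns. Call $I$ dispensable for $\Phi$ if $\Phi^\top\mathcal T_q\subset2(k+1)\Phi^\top\mathcal T_q(I^c)$. Among any $2(k+1)^2$ disjoint sets of sites, one is dispensable.*

*(b) Let $Q_1,\dots,Q_r$ be product states, quantum or classical. Let $|c|_I$ be the trace norm of the marginal of $\sum_lc_lQ_l$ on $I$. Call $I$ removable if $|c|_{[d]}\le r2^{r^3}|c|_{I^c}$ for all $c$. Among any $r^2$ disjoint sets, one is removable.*

*(c) Suppose that a property holds for the empty set and for one of any $J$ disjoint sets. Then there is a set $S$ with $|S|<J$ such that every maximal interval of $[d]\setminus S$ has the property.*

*Proof.* (a) Let $(\Phi^\top a_t)_t$ be a barycentric spanner of $\Phi^\top\mathcal T_q$. For each given set $I$, let column $t$ of $A_I$ hold the coordinates of $\Phi^\top(a_t)_I$. Every signed sum $\sum_I\pm(a_t)_I$ is a test, so $\sum_I|A_I(s,t)|\le1$. Hence some $I$ has $\sum_{s,t}|A_I(s,t)|\le1/2$.

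The inverse of $\mathrm{Id}-A_I$ then has $\ell_1$ operator norm at most $2$. The columns of $\mathrm{Id}-A_I$ are the coordinates of the vectors $\Phi^\top(a_t)_{I^c}$. Thus every element of $\Phi^\top\mathcal T_q$ is a combination of these vectors with coefficients of $\ell_1$ norm at most $2(k+1)$.

(b) Enlarge one set so that the sets form a partition into blocks. This only strengthens the claim. Split a union of at least $r$ blocks into $r$ groups, each containing a block. Let $Q_l^{(i)}$ be the marginal of $Q_l$ on group $i$. Then
$$\sum_lc_l\bigotimes_{i=1}^r\big(Q_l^{(i)}-Q_i^{(i)}\big)=0.$$
Expanding shows that $|c|$ on the union is at most $2^r$ times its largest value on a union of fewer blocks. Iterating gives $|c|_{[d]}\le2^{r^3}\max_{\psi\in\Psi}|c^\top\psi|$. Here $\Psi$ consists of the vectors $(\mathrm{tr}\,Q_lO)_l$, where $O$ is Hermitian, has norm at most one, and acts on fewer than $r$ blocks.

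A barycentric spanner of $\Psi$ involves at most $r(r-1)$ blocks. For an unused block $I$, we have $\max_\Psi|c^\top\psi|\le r|c|_{I^c}$.

(c) Scan the sites, extending the current interval while it has the property. When a site destroys the property, put that site in $S$ and start a new interval after it. The failed extensions are disjoint, so there are fewer than $J$ of them. ∎

**Lemma 4.** *Let $P=\sum_lw_lP_{p_l}$ and $P'=\sum_iw_i'P_{p_i'}$ be classical, each with at most $k$ components and nonnegative weights. For every $l$, either $w_l\le5^{2k}\|P-P'\|_1$ or $\chi(p_l,p_i')\lesssim1$ for some $i$.*

*Proof.* Put $K=400k$. There are fewer than $2k$ other components. Hence, for some $D\in\{1,K,\dots,K^{2k-1}\}$, none has $\chi$-distance from $p_l$ in $(D,KD]$. Call a component near or far according as its distance is at most $D$ or exceeds $KD$. If some $p_i'$ is near, we are done.

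Otherwise, each far component has at least $(KD-1)/3$ disjoint intervals that each contribute at least $1$ to its distance from $p_l$. Discard those on which some near component has distance above $1/100$ from $p_l$. At most $100kD$ are discarded, so at least $2k$ remain.

We can now choose pairwise disjoint intervals, one for each far component. To do so, repeatedly take the available interval with the smallest right endpoint. It meets at most one interval of each other component.

On each chosen interval, take the function from Lemma 1(d), with mean $1$ under $P_{p_l}$ and mean $0$ under the far component. Its mean under a near component is at least $1-5\cdot2/10=0$. The product $g$ of these functions has $|g|\le5^{2k}$, $P[g]\ge w_l$ and $P'[g]=0$. ∎

**Lemma 5.** *Let $q$ be classical and let $M$ be a real matrix.*

*(a) For any sets $I,I'$, one can find in polynomial time $a\in\mathcal T_q(I)$ and $v\in\mathcal T_q(I')$ such that $a^\top Mv$ is at least $\kappa$ times its maximum. Here $\kappa>0$ is an absolute constant.*

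*(b) Put $M_1=M$. For $t=1,\dots,k+1$, apply (a) to $M_t,I,I^c$ to obtain pivots $a_t,v_t$, and set*
$$\pi_t=a_t^\top M_tv_t,\qquad M_{t+1}=M_t-M_tv_ta_t^\top M_t/\pi_t.$$
*If $\pi_t=0$, stop and set the remaining pivots to zero. Suppose that $(a_s^\top Mv_t)_{s,t}$ is entrywise within $\theta$ of a matrix of rank at most $k$. Then every $a\in\mathcal T_q(I)$ has coefficients $|c_t|\lesssim1$ such that*
$$\Big|\Big(a-\sum_tc_ta_t\Big)^\top Mv\Big|\lesssim\theta\quad\text{for all }v\in\mathcal T_q(I^c).$$
*If $a^\top Mv_t=0$ for all $t$, one may take $c=0$.*

*Proof.* (a) Replace the entries of $a$ and $v$ by vectors, and impose the test constraints on their lengths. This relaxation is a semidefinite program. Solve it within a factor of two, and fix the lengths. By Grothendieck's inequality, some choice of signs in place of the unit vectors retains a constant fraction of the value. Alon and Naor (2006) give a deterministic polynomial-time algorithm that maximizes a bilinear form over signs up to an absolute constant.

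(b) For $a\in\mathcal T_q(I)$,
$$a^\top M_{t+1}=a^\top M_t-(a^\top M_tv_t/\pi_t)\,a_t^\top M_t,$$
and the multiplier is at most $1/\kappa$ in absolute value. By induction, $a^\top M_t=(a-\sum_{s<t}c_sa_s)^\top M$ with $|c_s|\lesssim1$. If all $a^\top Mv_s$ vanish, then $a^\top M_t=a^\top M$.

It suffices to find $t$ with $\pi_t\lesssim\theta$, so assume that no $\pi_t$ is zero. Gaussian elimination gives $(a_s^\top Mv_t)=\mathsf L\,\mathrm{diag}(\pi_t)\,\mathsf U$. The factors are unit triangular with entries bounded by $1/\kappa$, so their inverses are bounded. Thus $\mathrm{diag}(\pi_t)$ is within $O(\theta)$ of a singular matrix, and $\min_t\pi_t\lesssim\theta$. ∎

**Lemma 6.** *Let $q,m_1,\dots,m_r$ be classical state tuples with $\|\cdot\|_{m_l}\lesssim\|\cdot\|_q$. Put $\nu=\sum_lc_lP_{m_l}$. For every traceless classical $e$,*
$$\Big\|\sum_lc_l\partial_eP_{m_l}\Big\|_1\lesssim L\|e\|_q\big\{\|\nu\|_1+\exp(-L)\|c\|_1\big\}.$$

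*Proof.* Normalize so that $\|e\|_q=L$. Any sign vector supported on at most $L$ sites is a test. Hence fewer than $L$ sites have $\|e(j)\|_1>1$, and these norms sum to at most $L$. The derivative at site $j$ is the tensor product of $e(j)$ with a marginal of $\nu$. These sites thus contribute at most $L\|\nu\|_1$, and we set $e$ to zero on them.

The positive and negative parts of $e(j)$ have a common mass $t_j\le1$. We have $e=(e^+-tm_l)-(e^--tm_l)$, where $(tm_l)(j)=t_jm_l(j)$. For $v\in\{e^+,e^-\}$, it suffices to bound the derivative at zero of
$$\Phi(s)=\sum_lc_lP_{m_l+s(v-tm_l)}.$$
For $0\le s\le1$, the measure $\Phi(s)$ is the image of $\nu$ under a Markov kernel. The kernel replaces site $j$, with probability $st_j$, by a draw from $v(j)/t_j$. Hence $\|\Phi(s)\|_1\le\|\nu\|_1$.

Centering a test under $m_l$ shows that $\|v-tm_l\|_{m_l}\le2\|v\|_{m_l}\lesssim L$. By Lemma 1(c), $\|\Phi(s)\|_1\le\exp\{O(L)\}\|c\|_1$ for complex $|s|=2$. So a Taylor polynomial of degree $O(L)$ approximates $\Phi$ on $[0,1]$ within $\exp(-L)\|c\|_1$.

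Markov's inequality states that a real polynomial $p$ of degree $\ell$ satisfies $|p'(0)|\le2\ell^2\max_{[0,1]}|p|$. Apply it after pairing the Taylor polynomial with any function bounded by one. This gives $\|\Phi'(0)\|_1\lesssim L^2\{\|\nu\|_1+\exp(-L)\|c\|_1\}$. ∎
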